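# Hilbert's thirteenth problem for $C^1$ superpositions, and open systems that cannot be assembled

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth function of three variables that is a finite superposition of $C^1$ functions of two variables satisfies an algebraic differential equation on an open set. The same holds for a smooth function of two variables built from $C^1$ functions of one variable and addition. This gives explicit analytic functions with no such representation, and proves both parts of a conjecture attributed to Kolmogorov. Consequently, there is an analytic open dynamical system with three inputs that no wiring of two-input $C^1$ systems reproduces, whatever their number and state dimensions.

## 1. Introduction

Vagner, Spivak and Lerman [VSL] showed that open dynamical systems form an algebra over the operad of wiring diagrams. Their aim was to describe how complex systems are assembled from simpler ones. The basic converse question is whether every system can be so assembled, say from boxes with at most two inputs. For boxes without memory, this is the superposition question of Hilbert's thirteenth problem. The answer depends on the regularity of the boxes.

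### Previous results

- **Continuous components.** Every continuous function on a cube is a superposition of continuous functions of one variable and addition (Kolmogorov [K], following Arnold [A]).
- **Analytic or $C^\infty$ components.** A superposition of functions of fewer variables satisfies an algebraic differential equation, so some analytic functions are not superpositions (Hilbert [H], Ostrowski [O]). The argument differentiates the components a number of times that grows with the size of the superposition.
- **Finitely smooth targets.** If $n/p>k/q$ and $p,q\ge1$, some $C^p$ function of $n$ variables is not a superposition of $C^q$ functions of $k$ variables (Vitushkin [V1]). This says nothing about $C^\infty$ or analytic targets.
- **Linear superpositions with fixed inner functions.** Fix continuous $p_i$ and $C^1$ functions $q_i$ on a square. The sums $\sum p_i\,g_i(q_i)$ with continuous $g_i$ are nowhere dense and omit an analytic function (Vitushkin and Henkin [V2, He, VH]). Fridman [F] proved nowhere density of the sums $\sum g_i\circ\Phi_i$ for fixed $C^2$ maps $\Phi_i:[0,1]^3\to\mathbb R^2$.

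These results leave the following conjecture, attributed to Kolmogorov. See [VH, V3] for the history of the problem.

> Some analytic function of three variables is not a superposition of $C^1$ functions of two variables. Some analytic function of two variables is not a superposition of $C^1$ functions of one variable and addition.

To my knowledge both statements were open, even with $C^1$ replaced by $C^q$ for any finite $q$.

### New results

Let $n\in\{2,3\}$ and let $U\subset\mathbb R^n$ be open and nonempty. A *$C^1$ network* on $U$ is a finite list of functions, called *nodes*. The list starts with the coordinates. Each later node is either a polynomial in earlier nodes or a $C^1$ function of $n-1$ earlier nodes. The nodes of such networks are exactly the superpositions in the conjecture.

We also allow a merely continuous last layer. A *weak superposition* is a polynomial in finitely many functions, each a continuous function of $n-1$ nodes.

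**Theorem A.** *If $f\in C^\infty(U)$ is a weak superposition, then on some nonempty open set the partial derivatives $\partial^\alpha f$ satisfy a nontrivial polynomial equation with constant coefficients.*

**Corollary B.** *The analytic functions*
$$F_2(x,y)=\sum_{k\ge1}x^{k!}y^k,\qquad F_3(x,y,z)=\sum_{k\ge1}x^{k!}y^kz^{2^k}$$
*are not weak superpositions on any nonempty open subset of $(-1,1)^n$. The same holds for a residual set of functions in $C^\infty(U)$. In particular, both parts of the conjecture are true.*

Thus no finite Kolmogorov–Arnold network with $C^1$ activations, of any depth, represents $F_2$.

For the dynamical statement, a *box* is a system $\dot s=g(s,v)$, $y=h(s,v)$, with any finite numbers of real states and outputs. The systems of [VSL] have readouts independent of $v$. We also allow instantaneous readouts and boxes with no state. Wiring diagrams may have feedback, provided every loop passes through a box whose readout does not depend on its input.

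A wiring *reproduces* a system if, from some pair of initial states, the two outputs agree for a short time for every constant input in some nonempty open set.

**Corollary C.** *For $n\in\{2,3\}$, the open system $\dot x=F_n(v)$, $y=x$ is not reproduced by any finite wiring of polynomial boxes and $C^1$ boxes with at most $n-1$ real inputs. The same holds with a generic smooth function in place of $F_n$.*

In contrast, Kolmogorov's theorem shows that on compact sets every open system on Euclidean spaces is a wiring of adders, integrators and *continuous* one-input boxes.

The main work is the following regularization theorem.

**Theorem D.** *Let $\pi_1,\dots,\pi_N:U\to\mathbb R^{n-1}$ be $C^1$ submersions whose kernels $\ker d\pi_i$ are pairwise distinct at every point. Let $R(x;u_1,\dots,u_N)$ and $S(x;u_1,\dots,u_N)$ be multilinear in the vectors $u_i\in\mathbb R^{n_i}$, with coefficients $C^1$ in $x$. Suppose continuous functions $u_i$ satisfy*
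$$R\big(x;u_1(\pi_1x),\dots,u_N(\pi_Nx)\big)=0,\qquad S\big(x;u_1(\pi_1x),\dots,u_N(\pi_Nx)\big)\ne0$$
*on $U$. Then some $C^1$ functions satisfy the same conditions on a nonempty open subset.*

Each differentiation of an identity uses up our one derivative, and Theorem D restores it.

The proof borrows integration along level curves from Vitushkin and Henkin. It also uses Lyapunov–Schmidt reduction and the idea of deflation from numerical algebraic geometry [LVZ].

Throughout, to *shrink* means to pass to a nonempty open subset. After shrinking, any given continuous function is identically zero or nowhere zero.

## 2. Theorem D implies the other results

### Proof of Theorem A

List the coordinate projections $U\to\mathbb R^{n-1}$. Then go through the $(n-1)$-tuples of nodes used as arguments, in order of use, ending with those of the last layer. After shrinking, each tuple has constant rank. It is then a $C^1$ function of a submersion to $\mathbb R^{n-1}$ whose components are chosen from the tuple and the coordinates. Append this submersion to the list.

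We obtain $\pi_1,\dots,\pi_N$. On any open subset of $U$, let $\mathcal A_m$ be the algebra generated by all continuous functions of $\pi_i$, for each $i\le m$, with $\mathcal A_0=\mathbb R$. By the chain rule and induction along the network,
$$f\in\mathcal A_N,\qquad\text{and the entries of }d\pi_m\text{ lie in }\mathcal A_{m-1}.\tag{1}$$
After shrinking, two kernels agree everywhere or nowhere. In the first case the later submersion is locally a function of the earlier one, and we delete it. So we may assume that the kernels are pairwise distinct.

For a polynomial $Q$ in variables $Y_\alpha$, let $Q[f]$ denote its value at $Y_\alpha=\partial^\alpha f$. Say that $f$ has *level $m$* if, on some open subset, $Q[f]=0$ for a nonzero $Q$ with coefficients in $\mathcal A_m$. By (1), $f$ has level $N$. We show that level $m\geq1$ implies level $m-1$. Level $0$ is the theorem.

Write
$$Q=\sum_{a=1}^r e_a(\pi_m)\,Q_a,$$
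where the $Q_a$ have coefficients in $\mathcal A_{m-1}$. Choose $Q$ and the open set so that $r$ is minimal.

Each coefficient of $Q$ is a sum of products with one factor that is a function of $\pi_i$ for each $i\le m$. Collect all factors belonging to $\pi_i$ into a vector $u_i$. The equation $Q[f]=0$ is multilinear in the $u_i$, with smooth coefficients. Any chosen nonzero coefficient of $Q$ is also multilinear in them. By Theorem D we may therefore assume that all factors are $C^1$. By minimality and shrinking, $Q$ and $Q_1$ are nonzero polynomials at every point.

The signed minors of $d\pi_m$ give a nowhere zero vector field $X$, with components $X^l\in\mathcal A_{m-1}$, such that $X\pi_m=0$. Let $\mathcal D$ act as $X$ on coefficients, and put $\mathcal DY_\alpha=\sum_lX^lY_{\alpha+\mathbf e_l}$. Then
$$Q':=Q_1\mathcal DQ-Q\mathcal DQ_1=\sum_{a=2}^re_a(\pi_m)\big(Q_1\mathcal DQ_a-Q_a\mathcal DQ_1\big).$$
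The brackets have coefficients in $\mathcal A_{m-1}$, and $Q'[f]=0$. Minimality gives $Q'=0$. Hence $\rho=Q/Q_1$ satisfies $\mathcal D\rho=0$.

Suppose $\rho$ depends on some $Y_\alpha$, and let $k$ be the largest such order $|\alpha|$. The terms of order $k+1$ in $\mathcal D\rho$ must cancel, so
$$(X\cdot\xi)\sum_{|\alpha|=k}\frac{\partial\rho}{\partial Y_\alpha}\,\xi^\alpha=0\qquad\text{for all }\xi\in\mathbb R^n.$$
This is impossible. Thus $Q=\rho(x)Q_1$ with $\rho$ nowhere zero, and $Q_1[f]=0$. So $f$ has level $m-1$. ∎

### Proof of Corollary B

We use a classical gap argument. Suppose $F=F_3$ satisfies an algebraic differential equation with polynomial coefficients on an open set, and hence on the whole cube. Rewrite it as a polynomial equation $Q(F)=0$ in the functions $\vartheta^\alpha F$, where $\vartheta=(x\partial_x,y\partial_y,z\partial_z)$. Take $Q$ of least degree in these variables, with partial derivatives $Q_\alpha$.

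Let $F^{<k}$ be the sum of the first $k-1$ terms. The polynomial $Q(F^{<k})$ is divisible by $x^{k!}$ and has $x$-degree $O((k-1)!)$. So it vanishes for large $k$. Taylor expansion about $F$, modulo $x^{2\cdot k!}$, now gives
$$\sum_\alpha (k!,k,2^k)^\alpha\,Q_\alpha(F)\equiv0\pmod{x^{k!}}.$$
No nonzero polynomial vanishes at $(k!,k,2^k)$ for all large $k$. Comparing each Taylor coefficient gives $Q_\alpha(F)=0$ for all $\alpha$, contradicting minimality. The proof for $F_2$ is identical. Theorem A gives the first assertion.

Next fix a closed rational ball in $U$ and bounds on order and degree. The functions that satisfy a nontrivial constant-coefficient equation with these bounds on that ball form a closed set, as one sees by normalizing the coefficients. This set contains no function that equals, on the ball, a polynomial plus a nonzero multiple of a rescaled $F_n$. So it is nowhere dense. Baire's theorem finishes the proof. ∎

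### Proof of Corollary C

Write the wired system as $\dot w=\Xi(w,v)$, $y=H(w,v)$, with initial state $w_0$. With $w$ frozen at $w_0$, all signals on wires are nodes of a $C^1$ network in $v$. By the chain rule, $\partial_wH(w_0,v)\,\Xi(w_0,v)$ is a weak superposition. It equals $\dot y(0)=F_n(v)$, contradicting Corollary B. ∎

## 3. Preparation for Theorem D

The case $n=2$ follows from $n=3$: adjoin one variable to $U$ and to every $\pi_i$, and freeze it at the end. From now on $n=3$.

Averaging the linearized equation along fibres expresses each unknown through the others, and repeated averaging is smoothing. There are two obstacles.

1. The equation may degenerate on a dense set of short arcs. Section 4 constructs compact domains on which the averaging is uniform and stays within the domains.
2. Several families of fibres may lie in a common family of surfaces. The solution may then have free parameters that vary roughly from surface to surface. Sections 5–7 find these parameters and reset them.

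Section 8 proves that the resulting solution is $C^1$.

### The geometry

Let $X_i$ be a continuous vector field spanning $\ker d\pi_i$. Go through the pairs $i\ne j$. Whenever $X_i,X_j$ have a common $C^1$ first integral without critical points on some open subset, shrink to that subset and record the integral.

After further shrinking and discarding repeated foliations, we have a finite set $\Sigma$ of $C^1$ submersions $\sigma:U\to\mathbb R$. Write $i\in\sigma$ when $d\sigma(X_i)\equiv0$. We may assume the following.

- If $i\in\sigma$, then $\sigma=\sigma_i\circ\pi_i$ with $\sigma_i\in C^1$. If $i\notin\sigma$, then $d\sigma(X_i)$ is nowhere zero.
- Distinct $\sigma,\sigma'$ have independent differentials and **share at most one index**. This holds because any two of the $X_i$ with $i\in\sigma$ span $\ker d\sigma$.
- Call $i\ne j$ *skew* if they lie in no common $\sigma$. A skew pair has no common $C^1$ first integral without critical points on any open set.

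Shrink again so that each $(\pi_i,s)$ is a chart for some linear function $s$, with inverse $x_i(t,s)$. For $i\in\sigma$, choose a chart $(z,q)=(\sigma_i,q_{\sigma i})$ on $\pi_i(U)$. We may assume that $(\sigma,q_{\sigma i}\pi_i,q_{\sigma j}\pi_j)$ is a chart for distinct $i,j\in\sigma$, and that $(\sigma_i,\sigma'_i)$ is a chart for distinct $\sigma,\sigma'\ni i$.

### Tests

A *system* is a vector-valued polynomial $R(x;u)$ with coefficients $C^1$ in $x$. For a continuous solution, let $p_i(x)$ be the matrix $\partial R/\partial u_i$ evaluated along that solution.

An *$r$-test* for $t\in\pi_i(U)$ is a finite set $T\subset\pi_i^{-1}(t)$ with the following property. For any lines $L_1,\dots,L_r$ through $0\in\mathbb R^2$, the set
$$T'=\{x\in T:\ d\pi_iX_j(x)\notin L_1\cup\dots\cup L_r\text{ for all }j\text{ skew to }i\}$$
is nonempty, and $\bigcap_{x\in T'}\ker p_i(x)=0$.

The space of lines is compact. So a test remains a test if its points move slightly while staying on a common fibre, or if $p_i$ is slightly perturbed.

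**Lemma 1.** *In Theorem D we may assume that, for all $i$, $r$ and open $V\subset U$, the points having an $r$-test in $V$ form an open dense subset of $\pi_i(V)$.*

*Proof.* Among all continuous solutions with $S\ne0$ on nonempty open subsets, choose one with the largest number of constant coordinates. Absorb these constants into the coefficients. Then $R$ is affine in each remaining vector $u_i$. We claim that every nonempty open $V$ contains:

(a) finitely many points on one $i$-fibre at which the kernels of $p_i$ have zero intersection;

(b) for each $j$ skew to $i$, two points on one $i$-fibre at which the lines $\mathbb R\,d\pi_iX_j$ differ.

Suppose (a) fails. The common kernel of $p_i$ on $V\cap\pi_i^{-1}(t)$ is nonzero for every $t$. Its dimension is upper semicontinuous. Near a point $t_0$ of minimal dimension it therefore has a continuous section $h$ with some coordinate $h^a\ne0$. Replace $u_i$ by
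$$u_i+\frac{u_i^a(t_0)-u_i^a}{h^a}\,h.$$
This preserves $R=0$, preserves $S\ne0$ near the fibre over $t_0$, and makes one more coordinate constant. That is a contradiction.

Suppose (b) fails. Then the line $\mathbb R\,d\pi_iX_j(x)$ depends only on $\pi_ix$. Choose linear coordinates $(a,b)$ on the target of $\pi_j$ such that a level surface $M$ of $a\pi_j$ is locally transverse to $X_i$. Then $b\pi_j\circ(\pi_i|_M)^{-1}\circ\pi_i$ is a common first integral without critical points. This contradicts skewness.

For fixed $V$, the fibres satisfying (a) and (b) thus form an open dense subset of $\pi_i(V)$. Apply this to all rational balls. For $t$ outside a meagre set, every arc of the fibre over $t$ satisfies (a) and (b).

On such an arc, the points avoiding $r$ given lines form a dense open subset by (b). That subset contains points as in (a). Compactness of the space of lines gives a finite test. ∎

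It now suffices to find $C^1$ solutions of $R=0$, on some fixed open subset, that are arbitrarily uniformly close to this solution.

## 4. Domains that contain their own tests

An *$m$-frame* consists of open sets $D_j\Subset\pi_j(U)$ for $j\le m$, and sets $B_\sigma\subset\mathbb R$ for $\sigma\in\Sigma$. Each $B_\sigma$ is a finite union of bounded open intervals with disjoint closures. Put
$$\Omega_i=\{x\in U:\ \pi_jx\in D_j\ (j\le m,\ j\ne i),\ \ \sigma(x)\in B_\sigma\ (\sigma\not\ni i)\}.$$
Define $\Omega$ in the same way, using all $j\le m$ and all $\sigma$. For $i\le m$ put
$$A_i^\circ=\{t\in D_i:\ \sigma_i(t)\in B_\sigma\text{ for all }\sigma\ni i\},\qquad A_i=\overline{A_i^\circ}.$$
If $x\in\Omega_i$ and $\pi_ix\in A_i$, then $x\in\overline\Omega$, because $\pi_i$ is open. In that case $\pi_jx\in A_j$ for every $j\le m$.

The frame is *$r$-closed* if $\Omega\ne\emptyset$ and, for all $i\le m$, every point of $A_i$ has an $r$-test in $\Omega_i$.

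We use two operations on frames.

- A *cut* replaces $B_\sigma$ by a finite union of intervals that is relatively compact in a prescribed dense open subset of $B_\sigma$.
- A *puncture* replaces $D_j$ by an open set relatively compact in $D_j\setminus Y$, where $Y$ is compact and contains no regular $C^1$ arc.

An operation is *large* if the new set contains a sufficiently large compact part of the permitted open set.

**Persistence.** Fix an open set $V$. Suppose every point of some compact set has an $r$-test in $\Omega_i\cap V$. This remains true after a large cut or puncture.

Indeed, either the operation leaves $\Omega_i$ unchanged, or the forbidden set is closed and nowhere dense in each $i$-fibre of $\Omega_i$. Move the tests off it and use compactness. Large operations likewise preserve $\Omega\cap V\ne\emptyset$, and the inclusion of a given compact set in $\pi_i\Omega_i$.

**Proposition 2.** *For every $r\ge1$ there is an $r$-closed $N$-frame.*

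*Proof.* Any $0$-frame with $\Omega\ne\emptyset$ is closed for every $r$. We turn an $(r+2)$-closed $(m-1)$-frame into an $r$-closed $m$-frame.

**Step 1.** We arrange that some open $P\Subset\pi_m\Omega_m$ satisfies the following condition.

$(*)$ The set $\Omega\cap\pi_m^{-1}P$ is nonempty, and every point of $A_j$, for $j<m$, has an $(r+1)$-test in $\Omega_j\cap\pi_m^{-1}P$.

Let $x\in\Omega_i$ lie over a point of $A_i$, and let $j\ne i$. Then $t=\pi_jx$ lies in $D_j\cap A_j$. At most one value $\sigma_j(t)$ is an endpoint of $B_\sigma$, namely for the $\sigma$ containing both $i$ and $j$. Hence $t$ has a neighbourhood in $D_j$ that meets $A_j^\circ$ in the interior of a closed disc with $C^1$ boundary.

For each $j$ in turn, replace $D_j$ by a finite union of such neighbourhoods. By compactness we can keep the frame $(r+2)$-closed. Now each $A_j$ is a finite union of closed $C^1$ discs.

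For each $\sigma\ni m$, make a large cut of $B_\sigma$ avoiding the critical values of the functions $\sigma_j$ on the boundaries of these discs. These values form a compact null set, by Sard's theorem in dimension one.

Let $t\in A_j$ lie in one of the discs. If $t$ is on its boundary, then $t$ has an $(r+1)$-test at whose points $d\pi_jX_m$ is transverse to that boundary. When $j,m$ are skew, obtain it by discarding points from an $(r+2)$-test. Otherwise transversality follows from the cut.

From each test point, a short move along its $m$-fibre reaches a point over the interior of the disc, and hence in $\Omega_m$. If $t$ is interior, no move is needed. So the test lies in $\pi_m^{-1}(\pi_m\Omega_m)$. Compactness gives $P$.

**Step 2.** Assume $(*)$, and let $O\subset P$ be open and dense. We claim that arbitrarily large punctures, and cuts of sets $B_\sigma$ with $\sigma\ni m$, give a frame and an open $C\Subset O$ satisfying the following condition.

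$(**)$ The set $\Omega\cap\pi_m^{-1}C$ is nonempty, and every point of $A_j$, for $j<m$, has an $r$-test in $\Omega_j\cap\pi_m^{-1}C$.

Treat $j=1,\dots,m-1$ in turn. Let $Y$ be the compact set of points of the current $A_j$ that have no $r$-test in $\Omega_j\cap\pi_m^{-1}O$.

Suppose $j,m$ are skew, and that $Y$ contains a regular arc $t(\theta)$. By $(*)$, the point $t(0)$ has an $r$-test in $\Omega_j\cap\pi_m^{-1}P$ on which $d\pi_jX_m$ is not parallel to $t'(0)$. Near each test point, the map $(\theta,s)\mapsto\pi_mx_j(t(\theta),s)$ is a local diffeomorphism. So for generic small $\theta$ all the test points can be moved into $\pi_m^{-1}O$, over $t(\theta)$. This contradicts $t(\theta)\in Y$. Thus $Y$ contains no regular arc, and we puncture $D_j$ along $Y$.

Suppose instead that $j,m\in\sigma$. For generic $z$, the set $O$ is dense in the curve $P\cap\{\sigma_m=z\}$. Arcs of $j$-fibres at level $z$ project onto arcs of this curve, so $z\notin\sigma_j(Y)$. Thus the compact set $\sigma_j(Y)$ is nowhere dense, and we cut it out of $B_\sigma$.

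In both cases the operation removes $Y$ and leaves $\Omega_j$ unchanged. Persistence preserves $(*)$ and what was achieved for earlier $j$. At the end, compactness gives $C$.

**Step 3.** Let $(D,B)$ be the frame from Step 1. The cuts in Step 2 do not affect $\Omega_m$, so we denote that set by $\Omega_m(D)$.

By Lemma 1, the set $O^1$ of points of $P$ with an $r$-test in $\Omega_m(D)$ is open and dense. Step 2 gives $(D^1,B^1)$ and $C^1\Subset O^1$. By persistence, we can arrange that $(D,B^1)$ still satisfies $(*)$ and that $\overline P\subset\pi_m\Omega_m(D^1)$.

Hence the set $O^2$ of points of $P$ with an $r$-test in $\Omega_m(D^1)$ is also open and dense. Apply Step 2 to $(D,B^1)$ and $O^2$, obtaining $(D^2,B^2)$ and $C^2\Subset O^2$. By persistence, we can arrange that every point of $\overline{C^1}$ has an $r$-test in $\Omega_m(D^2)$, and that $(D^1,B^2)$ satisfies $(**)$ with $C^1$.

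The sets $D_j^1\cup D_j^2$ for $j<m$, together with $D_m=C^1\cup C^2$ and the sets $B_\sigma^2$, form an $r$-closed $m$-frame. ∎

From now on we work on a $1$-closed $N$-frame. A *solution* means continuous functions $u_i$ on $A_i$ that satisfy the system on $\Omega$, and for which the frame is $1$-closed. The equation then holds on $\overline\Omega\cap U$. Being $1$-closed is stable under small uniform changes of the solution and under large cuts.

## 5. The linearized equation on a surface

Choose a continuous cutoff $\chi_i\ge0$, compactly supported in $\Omega_i$ and positive on a test for every point of $A_i$. On the fibres over $A_i$ put
$$w_i=\Big(\int\chi_i\,p_i^{T}p_i\,ds\Big)^{-1}\chi_i\,p_i^T,\qquad\text{so that}\qquad\int w_ip_i\,ds=I.\tag{2}$$

Fix $\sigma\in\Sigma$ and $z\in\overline{B_\sigma}$. Define $\Omega^z$, and $A_i^z$ for $i\in\sigma$, by replacing the condition "$\sigma\in B_\sigma$" in the definitions of $\Omega$ and $A_i^\circ$ by "$\sigma=z$". Tests for points of $A_i^z$ lie in $\Omega^z$.

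Let $K_\sigma(z)$ be the space of tuples $(h_i)_{i\in\sigma}$, with $h_i\in L^\infty(A_i^z)$, such that
$$\sum_{i\in\sigma}p_i\;h_i\circ\pi_i=0\quad\text{a.e. on }\Omega^z.\tag{3}$$
Multiply (3) by $w_i$, integrate along the fibre and change variables. This gives
$$h_i(t)=\sum_{j\in\sigma,\ j\ne i}\int k_{ij}(t,q)\,h_j(z,q)\,dq.\tag{4}$$
Here $k_{ij}$ is continuous and compactly supported on $A_i\times\mathbb R$, and $k_{ij}(t,\cdot)$ is supported in $A_j^{\sigma_i(t)}$. So the elements of $K_\sigma(z)$ are continuous, and $K_\sigma(z)$ is finite-dimensional by Arzelà–Ascoli.

**Lemma 3.** *Let $z_\nu\to z$, and let solutions $u^\nu$ converge uniformly to $u$. Let $K^\nu$ be the space $K_\sigma(z_\nu)$ for $u^\nu$, computed either on the same frame, or after increasing cuts of one $B_\tau$, $\tau\ne\sigma$, that exhaust a dense open set $O$.*

*Any sequence $h^\nu\in K^\nu$ of norm one has a subsequence converging to a nonzero element of $K_\sigma(z)$. The convergence is locally uniform in $q$ on $A_i^z$, restricted in the second case to $\tau_i\in O$ if $i\in\tau$. In particular, $\dim K^\nu\le\dim K_\sigma(z)$ for large $\nu$.*

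*Proof.* By persistence, one choice of cutoffs serves for all large $\nu$. The kernels in (4) then converge uniformly. Extend the $h^\nu_j$ by zero and pass to weak* limits $h_j$. The right sides of (4) converge along every convergent sequence of points $t_\nu\in A_i$ at level $z_\nu$. Their limit is a continuous function $\bar h_i$.

On the stated sets, $h_i=\bar h_i$. Thus $\bar h$ satisfies (3) on a dense subset of $\Omega^z$, and so everywhere on it. If $\bar h$ were zero on the sets $A_j^z$, the limits of the right sides of (4) would vanish, giving $\|h^\nu\|\to0$.

For the last assertion, choose $\dim K_\sigma(z)$ scalar point evaluations in the stated sets that separate $K_\sigma(z)$. They must separate $K^\nu$ for large $\nu$. ∎

## 6. Making every infinitesimal freedom an actual freedom

Let $\Sigma'\subset\Sigma$. A *family over $\Sigma'$* consists of solutions $u(\cdot;\lambda)$, for small $\lambda=(\lambda_\sigma)_{\sigma\in\Sigma'}$ with $\lambda_\sigma\in\mathbb R^{d_\sigma}$, such that:

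- $u_i$ depends only on those $\lambda_\sigma$ with $\sigma\ni i$;
- $u_i$ is *analytic in $\lambda$*. By this we always mean that it extends to a jointly continuous function, holomorphic in the parameter on a complex neighbourhood.

The columns of $\partial u/\partial\lambda_\sigma$, restricted to level $z$, lie in $K_\sigma(z)$. The family is *complete* at $\lambda$ if they span $K_\sigma(z)$ for all $\sigma\in\Sigma'$ and $z\in\overline{B_\sigma}$.

The dimension of the span is lower semicontinuous. So, by Lemma 3 and compactness, completeness at $0$ implies completeness on a closed neighbourhood of $0$. For the same reason, completeness on that neighbourhood survives a large cut of any $B_\tau$ with $\tau\notin\Sigma'$.

**Proposition 4.** *After cuts, there is a new system with a family over $\Sigma$ that is complete at $0$. Certain coordinates of any solution of the new system solve the original system. At $\lambda=0$, these coordinates are the original solution.*

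We need a finite-dimensional lemma. A *Weil algebra* is a finite-dimensional commutative algebra $W=\mathbb R\oplus\mathfrak m$ with $\mathfrak m$ a nilpotent ideal. Analytic maps can be evaluated at $W$-valued points by finite Taylor expansion about the real part. This respects composition and differentiation.

**Lemma 5 (deflation).** *Let $\mathcal E$ be a collection of real functions $\phi(z,e)$ with $\phi(z,0)=0$. Suppose each is defined for $z$ in an open subset of an interval $Z$, and is analytic in $e$ on a common ball about $0\in\mathbb R^d$.*

*Then there are a subinterval $Z'$, a Weil algebra $W$, and a map $\zeta(z,\mu)\in W^d$, analytic in a small finite-dimensional parameter $\mu$, with $\zeta(z,0)\in\mathfrak m^d$, such that for $z\in Z'$:*

1. *$\phi(z,\zeta(z,\mu))=0$ for all $\phi\in\mathcal E$ defined at $z$;*
2. *the image of $\partial_\mu\zeta(z,0)$ is the common kernel of the corresponding maps $\partial_e\phi(z,\zeta(z,0)):W^d\to W$.*

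*Moreover, one finite subset of $\mathcal E$ defines this kernel for all $z\in Z'$.*

*Proof.* Let $\rho$ be the least order of vanishing at $e=0$, over all $\phi$ and $z$. If $\rho=\infty$, take $W=\mathbb R$ and $\zeta=\mu$. Otherwise use lexicographic induction on $(d,\rho)$.

If $\rho=1$, then on a subinterval an analytic change of coordinates turns one $\phi$ into $e_d$. Set $e_d=0$ and use induction.

If $\rho\ge2$, adjoin all first $e$-derivatives to $\mathcal E$. This lowers $\rho$, so induction gives $W'$ and $\zeta'(z,\mu')$. Put
$$W=W'[\varepsilon_1,\dots,\varepsilon_d]/(\varepsilon_a\varepsilon_b)_{a,b},\qquad \zeta=\zeta'(z,\mu')+(I+M)\varepsilon,$$
with parameter $\mu=(\mu',M)$, where $M$ is a $d\times d$ matrix over $W'$.

Both $\phi$ and $\partial_e\phi$ vanish at $\zeta'$, which gives assertion 1. For $\xi=\xi_0+\sum\xi_b\varepsilon_b$, we have at $\mu=0$
$$\partial_e\phi(\zeta)\,\xi=\sum_b\varepsilon_b\,\partial_e\partial_{e_b}\phi(\zeta')\,\xi_0.$$
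So $\xi$ is in the common kernel exactly when $\xi_0\in\operatorname{im}\partial_{\mu'}\zeta'$, with the $\xi_b$ arbitrary. This gives assertion 2.

At one value of $z$, finitely many $\phi$ define the kernel. Nearby, their common kernel cannot grow in dimension. It contains $\operatorname{im}\partial_\mu\zeta$, which cannot drop in dimension. Shrinking $Z'$ gives the last assertion. ∎

*Proof of Proposition 4.* Start with $\Sigma'=\emptyset$. Given a complete family over $\Sigma'$, we adjoin one $\tau\notin\Sigma'$.

Use the weights (2) at $\lambda=0$. Let $\Lambda$ be a small product of open balls such that, on $\overline\Lambda$, the family is complete and the matrices $\int w_ip_i\,ds$ are invertible.

Let $\lambda^{(i)}$ be obtained from $\lambda$ by setting $\lambda_\sigma=0$ for $\sigma\not\ni i$. Since each $\sigma\in\Sigma'$ shares at most one index with $\tau$,
$$u_j(\cdot;\lambda^{(i)})=u_j(\cdot;0)\qquad\text{for distinct }i,j\in\tau.\tag{5}$$

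**Step 1: reduction to finitely many variables.** Fix $z_0\in B_\tau$. Choose a small interval $Z\ni z_0$ and finite unions $J_j$ of compact intervals, for $j\in\tau$, with $Z\times J_j\subset A_j^\circ$. By compactness we can require that $Z\times J_j$ contains $\pi_jx$ whenever $x\in\operatorname{supp}w_i$, $i\in\tau\setminus\{j\}$ and $\tau(x)\in Z$.

Let $\mathcal B=\prod_{j\in\tau}C(J_j;\mathbb R^{n_j})$, and let $u^z\in\mathcal B$ be the restriction of $u(\cdot;0)$ to level $z$. Define $\mathcal F(z,\cdot):\mathcal B\to\mathcal B$ by
$$\mathcal F(z,v)_i(q)=\int w_i\,R\big(x;(v_j)_{j\in\tau},(u_l(\cdot;0))_{l\notin\tau}\big)\,ds.$$
The integral runs along the $i$-fibre over $(z,q)$, and each function is evaluated at the appropriate projection of $x$.

The map $\mathcal F$ is continuous and is polynomial in $v$. Its $v$-derivative is a sum of multiplication operators and integral operators with continuous kernels, as in (4). It is therefore norm-continuous in $(z,v)$. At $v=u^z$ it is the identity plus a compact operator.

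Let $\Pi$ be a projection onto the range of $\partial_v\mathcal F(z_0,u^{z_0})$. Let $\ell:\mathcal B\to\mathbb R^d$ be bounded, linear and bijective on the kernel of that operator. After shrinking $Z$, the implicit function theorem gives $v(z,e)$, analytic in $e$, with
$$\Pi\mathcal F(z,v(z,e))=0,\qquad \ell\big(v(z,e)-u^z\big)=e,\qquad v(z,0)=u^z.\tag{6}$$

For $i\in\tau$, $\lambda\in\Lambda$, and any $t\in A_i$ at level $z\in Z$, define $\tilde v_i(t;\lambda,e)$ near $u_i(t;\lambda)$ by
$$\int w_i\,R\big(x;\ \tilde v_i,\ (v_j(z,e))_{j\in\tau\setminus\{i\}},\ (u_l(\cdot;\lambda^{(i)}))_{l\notin\tau}\big)\,ds=0.\tag{7}$$
By (5) and the finite-dimensional implicit function theorem, $\tilde v_i$ exists for small $e$. It is analytic in $(\lambda,e)$ and equals $u_i(t;\lambda)$ at $e=0$.

Let $\mathcal E$ consist of the components of the following functions of $(z,e)$:

(i) $R\big(x;(\tilde v_j(\cdot;\lambda,e))_{j\in\tau},(u_l(\cdot;\lambda))_{l\notin\tau}\big)$, for each $\lambda\in\Lambda$ and each local curve $x=x(z)$ in $\Omega$ with $\tau(x(z))=z$;

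(ii) $\tilde v_i(z,q;0,e)-v_i(z,e)(q)$, for each $i\in\tau$ and $q\in J_i$.

Apply Lemma 5. Over the resulting interval $Z'$ put
$$\hat u_i(\cdot;\lambda,\mu)=\tilde v_i(\cdot;\lambda,\zeta(z,\mu))\quad(i\in\tau),\qquad \hat u_l=u_l\quad(l\notin\tau).$$
By (i), these functions solve $R=0$ over $W$, for all $\lambda\in\Lambda$ and all small $\mu$.

**Step 2: the new system.** Every subinterval of $B_\tau$ contains such an interval $Z'$, so some disjoint collection of them has dense union. Make a large cut of $B_\tau$ inside that union, preserving closedness and the completeness of the old family on $\overline\Lambda$.

Finitely many intervals remain. Their finite subsets of $\mathcal E$ involve finitely many values of $\lambda$. Include all these values, and $0$, in a finite product set $E=\prod E_\sigma\subset\Lambda$.

For each $a\in E$, take a copy of the equation $R=0$ over $W$, in unknowns $u_i^a$. These are $W$-valued for $i\in\tau$ and real otherwise. Identify $u_i^a$ with $u_i^{a'}$ whenever $a^{(i)}=a'^{(i)}$. In real coordinates this is again a system.

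For each $\sigma\in\Sigma'$, take the tuple $(\lambda_\sigma^b)_{b\in E_\sigma}$ as the new $\sigma$-parameter. Take $\mu$ as the $\tau$-parameter. The new family is
$$u_i^a=\hat u_i\big(\cdot\,;(a_\sigma+\lambda_\sigma^{a_\sigma})_\sigma,\ \mu\big).$$

Different intervals of $B_\tau$ may use different $W$ and $\mu$. We equalize dimensions by adding idle parameters, trivial equations, and unknowns constrained to be zero. We patch the coefficients by cutoff functions of $\tau$.

The real part of the copy $a=0$ solves the old system, and is the old solution when all parameters vanish. At that point, the derivative of equation $a$ in $u_i^a$ is the old $p_i$ at $\lambda=a$, plus terms in $\mathfrak m$. Filtering by powers of $\mathfrak m$ shows that zero common kernels remain zero. So the frame is still $1$-closed.

**Step 3: completeness for $\tau$.** Let $h=(h_i^a)$ lie in the new $K_\tau(z)$, and write $\zeta=\zeta(z,0)$. By (ii), the copy $a=0$ of the solution equals $v(z,\zeta)$ on the sets $J_i$.

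Averaging the linearized equation for $a=0$ gives $\partial_v\mathcal F(z,v(z,\zeta))h^0=0$. The linearization of (6) is invertible over $W$, since its real part is invertible. Hence $h^0=\partial_ev(z,\zeta)\xi$ on the sets $J_i$, where $\xi=\ell h^0\in W^d$.

Next average the linearized equation for $a^{(i)}$ against $w_i$, and compare with the derivative of (7). This gives
$$h_i^a=\partial_e\tilde v_i(\cdot;a,\zeta)\,\xi\qquad\text{on }A_i^z.$$
It follows that $\xi$ is killed by the differentials of all functions (ii), and of all functions (i) with $\lambda\in E$. These include the finite defining subset from Lemma 5. So $\xi\in\operatorname{im}\partial_\mu\zeta$, and $h$ is a $\mu$-derivative of the family.

**Step 4: completeness for $\sigma\in\Sigma'$.** Let $h$ lie in the new $K_\sigma(z)$. Fix $b\in E_\sigma$, and let $[b]\in E$ have $\sigma$-coordinate $b$ and all other coordinates zero.

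The real part of $h^{[b]}$ lies in the old kernel at $\lambda=[b]$. By the old completeness, we may subtract a $\lambda_\sigma^b$-derivative of the family and assume that this real part vanishes.

At most one index of $\sigma$ is $W$-valued. So at most one term remains in the linearized equation for $[b]$, and the tests force it to vanish. Thus $h^{[b]}=0$.

Now let $a_\sigma=b$ and $i\in\sigma$. In the linearized equation for $a^{(i)}$, each other index $j\in\sigma$ contributes $h_j^{[b]}=0$. The tests give $h_i^a=0$. Doing this for each $b$ proves completeness, and finishes the induction. ∎

## 7. Resetting the free parameters

We now use the system and family of Proposition 4. A *gauge* for $\sigma$ is a family of vector-valued functionals
$$\gamma_\sigma^z(h)=\sum_{i\in\sigma}\int\varphi_i(z,q)\,h_i(z,q)\,dq,\qquad z\in\overline{B_\sigma}.$$
Here the matrices $\varphi_i$ are $C^1$, with compact support in
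$$\{t\in D_i:\ \sigma'_i(t)\in B_{\sigma'}\text{ for all }\sigma'\ni i,\ \sigma'\ne\sigma\}.$$
The number of rows may depend on the component of $\overline{B_\sigma}$.

**Proposition 6.** *There are gauges, and solutions $u$ arbitrarily close to $u(\cdot;0)$, such that each $\gamma_\sigma^z$ is injective on $K_\sigma(z)$ and each function $z\mapsto\gamma_\sigma^z(u)$ is $C^1$.*

*Proof.* Let $G=\partial u/\partial\lambda_\sigma$ at $\lambda=0$. By completeness and Lemma 3, $\dim K_\sigma(z)$ is constant on each component of $\overline{B_\sigma}$. For large cutoffs $\psi_i\ge0$ with the allowed supports, the Gram matrix $\sum_i\int\psi_iG_i^TG_i\,dq$ has exactly this rank for every $z$.

Its range is a continuous vector bundle over an interval, so it has a continuous basis. Use that basis to reparametrize $\lambda_\sigma$, linearly for each $z$. We may then assume that the columns of $G$ form a basis of $K_\sigma(z)$. Take $\varphi_i$ to be a close $C^1$-smooth approximation of $\psi_iG_i^T$ in the uniform norm. Then $\gamma_\sigma^zG$ is invertible for every $z$.

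Let $\mathcal C$ be the Banach space of tuples of continuous functions $\lambda_\sigma(z)$ on the sets $\overline{B_\sigma}$. For small $\lambda\in\mathcal C$, put
$$u_i^\lambda(t)=u_i\big(t;(\lambda_\sigma(\sigma_it))_{\sigma\ni i}\big).$$
This is a solution: at each $x$, it agrees with the member of the family with parameter $(\lambda_\sigma(\sigma(x)))_\sigma$.

Define a $C^1$ map $\Gamma$ from a neighbourhood of $0$ in $\mathcal C$ to $\mathcal C$ by $\Gamma(\lambda)_\sigma(z)=\gamma_\sigma^z(u^\lambda)$. The diagonal blocks of $\Gamma'(0)$ are invertible multiplication operators. The off-diagonal blocks are integral operators with continuous kernels, because $(\sigma_i,\sigma_i')$ is a chart. So $\Gamma'(0)$ is Fredholm.

Choose a finite-dimensional complement of its range consisting of $C^1$ functions $\eta$. The map $(\lambda,\eta)\mapsto\Gamma(\lambda)+\eta$ is a submersion at $0$. The image of every neighbourhood of $0$ therefore meets the dense subspace of $C^1$ functions. Hence $\Gamma(\lambda)$ is $C^1$ for some arbitrarily small $\lambda$.

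For small $\lambda$, the gauges remain injective on the kernels for $u^\lambda$, by Lemma 3 and compactness. ∎

## 8. Regularity

**Proposition 7.** *Every solution as in Proposition 6 is $C^1$ on the sets $A_i^\circ$.*

*Proof.* If $u$ is Lipschitz, put $\omega(\delta)=\delta$. Otherwise let $\omega$ be the least concave nondecreasing modulus of continuity common to all the $u_i$. The limit $\kappa=\lim_{\delta\to0}\delta/\omega(\delta)$ is $1$ in the first case and $0$ in the second. Extend each $u_j$ to $\mathbb R^2$ with modulus $O(\omega)$, by McShane's formula.

Fix $i$. Take sequences $t_\nu,t'_\nu\to t_0$ in $A_i$ with
$$\delta_\nu=|t'_\nu-t_\nu|>0,\qquad (t'_\nu-t_\nu)/\delta_\nu\to\theta.$$
For a $C^1$ map $\Phi(t,y)$ into $\mathbb R^2$, define
$$\Delta_j[\Phi]=\lim_\nu\frac{u_j(\Phi(t'_\nu,\cdot))-u_j(\Phi(t_\nu,\cdot))}{\omega(\delta_\nu)}.$$
The quotients are locally bounded, and we take the local weak* limit in $L^\infty$ along a fixed free ultrafilter. Let $\Delta$ be the corresponding limit of $(u_i(t_\nu')-u_i(t_\nu))/\omega(\delta_\nu)$.

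Call a quantity *determined* if it depends on the sequences only through $(t_0,\theta)$, and vanishes when $\kappa=0$. If a fixed injective linear map sends a quantity to a determined one, then that quantity is determined. We prove that $\Delta$ is determined.

We use the following fact. If $b_\nu\to b$ weak* in $L^\infty$, and $\Psi_\nu\to\Psi$ in $C^1$ with $\Psi$ a submersion, then
$$b_\nu\circ\Psi_\nu\to b\circ\Psi\quad\text{locally weak*}.\tag{8}$$
This holds because the push-forwards of a continuous compactly supported density converge in $L^1$.

**(a) Submersive families.** Let $g_\nu\to g$ uniformly, with common modulus $O(\omega)$, and let $\Phi(t_0,\cdot)$ be a submersion into their domain. Then the limit of
$$\big(g_\nu(\Phi(t'_\nu,\cdot))-g_\nu(\Phi(t_\nu,\cdot))\big)/\omega(\delta_\nu)$$
is determined.

To see this, let $g_\nu^*$ be the mollification of $g_\nu$ at scale $\delta_\nu$. The functions $(g_\nu-g_\nu^*)/\omega(\delta_\nu)$ are bounded, so by (8) their two contributions cancel in the limit.

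The functions $\delta_\nu\nabla g_\nu^*/\omega(\delta_\nu)$ are also bounded. They converge in distributions, hence weak*, to $0$ if $\kappa=0$ and to $\nabla g$ if $\kappa=1$. Integrate along the segment from $\Phi(t_\nu,y)$ to $\Phi(t'_\nu,y)$ and use (8). The limit is $0$ or $\nabla g(\Phi)\,\partial_t\Phi\,\theta$, respectively.

In particular, $\Delta_j[\Phi]$ is determined wherever $\partial_y\Phi(t_0,\cdot)$ has rank two.

**(b) The equation.** Let $x(t,y)$ be $C^1$, with values in $\overline\Omega\cap U$ for $t\in A_i$ near $t_0$. Subtract the equations at $x(t'_\nu,y)$ and $x(t_\nu,y)$, and divide by $\omega(\delta_\nu)$. Since $R$ is $C^1$,
$$\sum_jp_j(x(t_0,y))\,\Delta_j[\pi_jx]=-\kappa\,\partial_xR\;\partial_tx\;\theta.\tag{9}$$
The right side is determined.

**(c) Families inside a surface.** Let $\sigma\ni i$ and $z_0=\sigma_i(t_0)$. For $j\in\sigma$, use the chart $(z,q)$ to define
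$$H_j=\Delta_j\big[(t,q)\mapsto(\sigma_i(t),q)\big]\in L^\infty(A_j^{z_0}).$$
Suppose $\Phi(t,y)=(\sigma_i(t),q(t,y))$, where $q(t_0,\cdot)$ is a submersion into $A_j^{z_0}$. Split the increment of $u_j$ into a change of $z$ and a change of $q$. Apply (8) to the first part, and (a) with $g_\nu=u_j(\sigma_i(t_\nu'),\cdot)$ to the second. We find that
$$\Delta_j[\Phi]-H_j\circ q(t_0,\cdot)\quad\text{is determined.}\tag{10}$$

Now let $x(t,y)$, with $y\in\mathbb R^2$, locally parametrize the surface $\sigma=\sigma_i(t)$ near a point of $\Omega^{z_0}$. In (9), the terms with $j\notin\sigma$ are determined by (a). By (10), the function $\sum_{j\in\sigma}p_j\,H_j\circ\pi_j$ is therefore determined on $\Omega^{z_0}$.

The vector $\gamma_\sigma^{z_0}(H)$ is also determined, because $\gamma_\sigma^z(u)$ and the $\varphi_j$ are $C^1$. The gauge is injective on $K_\sigma(z_0)$, so $H$ is determined. By (10), so is $\Delta_j[\Phi]$.

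**(d) Families along a fibre.** For $j\ne i$, put $\Phi_j(t,s)=\pi_jx_i(t,s)$, for those $s$ with $x_i(t_0,s)\in\Omega_i$. We claim that $\Delta_j[\Phi_j]$ is determined. If $i,j$ lie in a common $\sigma$, this follows from (c).

Suppose they are skew. Fix $s_0$, and let $L$ be the line spanned by $\partial_s\Phi_j(t_0,s_0)$. The point $\Phi_j(t_0,s_0)\in A_j$ has a $1$-test. So there are finitely many points of $\Omega_j$ on its fibre at which the kernels of $p_j$ have zero intersection, and at which $d\pi_jX_l\notin L$ for all $l$ skew to $j$.

The last condition also holds if $l\neq j$ lies in a common $\sigma$ with $j$. Indeed, $i\notin\sigma$, so $d\sigma_j$ kills $d\pi_jX_l$ but does not kill $L$.

Apply (9) to $x(t,s,s')=x_j(\Phi_j(t,s),s')$ near these points. At $t=t_0$ this surface is transverse to every $X_l$ with $l\ne j$, so all those terms are determined by (a). Hence
$$p_j(x(t_0,s,s'))\,\Delta_j[\Phi_j](s)$$
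is determined. Multiply by $p_j^T$, integrate in $s'$, and sum over the chosen points. The resulting matrix is invertible for $s$ near $s_0$. This proves the claim.

Finally apply (9) to $x=x_i(t,s)$. It shows that $p_i\Delta$ is determined. By (2), $\Delta$ is determined.

**(e) Conclusion.** Suppose $u$ is not Lipschitz. Then $\Delta=0$ for all choices of $i$ and of the sequences. By compactness,
$$|u_i(t')-u_i(t)|\le\tfrac12\,\omega(|t'-t|)$$
whenever $t,t'\in A_i$ are close enough. So $\frac12\omega(\delta)+C\delta$ is a concave modulus for $u$, for some $C$. Minimality gives $\omega(\delta)\le2C\delta$, a contradiction.

Thus $u$ is Lipschitz, and $\Delta$ depends only on $(t_0,\theta)$. For every $t_0\in A_i^\circ$ and every coordinate direction $\theta$, the limit
$$\lim_{t\to t_0,\ \delta\downarrow0}\frac{u_i(t+\delta\theta)-u_i(t)}{\delta}$$
therefore exists. Since the base point $t$ is allowed to vary, the partial derivatives exist and are continuous. So $u_i$ is $C^1$ on $A_i^\circ$. ∎

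**Proof of Theorem D.** Apply Lemma 1 and Propositions 2, 4, 6 and 7. They give $C^1$ solutions of the original equation on a fixed nonempty open set $\Omega$, arbitrarily uniformly close to a solution with $S\ne0$. A close enough one has $S\ne0$ on a nonempty open subset. ∎

## 9. Scope

The theorems cover the two cases in the conjecture. We do not treat Lipschitz components, or components with three or more variables. The algebraic form of Hilbert's problem, about roots of equations of degree seven, is a separate question. Algebraic functions do satisfy algebraic differential equations, so Theorem A gives no obstruction for them.

## References

[A] V. I. Arnold, On functions of three variables, *Dokl. Akad. Nauk SSSR* 114 (1957), 679–681.

[F] B. L. Fridman, A nowhere dense space of linear superpositions of functions of several variables, *Math. USSR-Izv.* 6 (1972), 807–837.

[He] G. M. Henkin, Linear superpositions of continuously differentiable functions, *Dokl. Akad. Nauk SSSR* 157 (1964), 288–290.

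[H] D. Hilbert, Mathematical problems, *Bull. Amer. Math. Soc.* 8 (1902), 437–479.

[K] A. N. Kolmogorov, On the representation of continuous functions of several variables by superposition of continuous functions of one variable and addition, *Dokl. Akad. Nauk SSSR* 114 (1957), 953–956.

[LVZ] A. Leykin, J. Verschelde, A. Zhao, Newton's method with deflation for isolated singularities of polynomial systems, *Theoret. Comput. Sci.* 359 (2006), 111–122.

[O] A. Ostrowski, Über Dirichletsche Reihen und algebraische Differentialgleichungen, *Math. Z.* 8 (1920), 241–298.

[VSL] D. Vagner, D. I. Spivak, E. Lerman, Algebras of open dynamical systems on the operad of wiring diagrams, *Theory Appl. Categ.* 30 (2015).

[V1] A. G. Vitushkin, On Hilbert's thirteenth problem, *Dokl. Akad. Nauk SSSR* 95 (1954), 701–704.

[V2] A. G. Vitushkin, A proof of the existence of analytic functions of several variables not representable by linear superpositions of continuously differentiable functions of fewer variables, *Dokl. Akad. Nauk SSSR* 156 (1964), 1258–1261.

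[V3] A. G. Vitushkin, On Hilbert's thirteenth problem and related questions, *Russian Math. Surveys* 59:1 (2004), 11–25.

[VH] A. G. Vitushkin, G. M. Henkin, Linear superpositions of functions, *Russian Math. Surveys* 22:1 (1967), 77–125.
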